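\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\wt}{\widetilde}
\newcommand{\ovt}{\,\overline{\otimes}\,}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\begin{center}
\LARGE COMMUTING SUBALGEBRAS OF\\
GROUP MEASURE SPACE FACTORS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\bigskip

\begin{abstract}
We consider the crossed product $\cl N=L^\infty(X)\rtimes\Gamma$ for an
arbitrary probability measure preserving action of $\Gamma=SL_3(\bb Z)$, or of
any discrete subgroup of a simple Lie group with restricted root system $A_2$.
We prove that a von~Neumann subalgebra of $\cl N$ with no amenable direct
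summand has an amenable relative commutant. In particular, $\cl N$ never
contains a tensor product of two nonamenable factors. The result is sharp:
every lattice in such a group has a free ergodic action whose factor contains
$L(\bb F_2)\ovt\cl R$, and every lattice in any other simple Lie group of higher
rank has one whose factor contains $L(\bb F_2)\ovt L(\bb F_2)$. The proof turns
a uniform near containment in the $\|\cdot\|_2$--norm into a spectral measure on
the projective plane which commutes with the normalizer. It also shows that all
free ergodic actions of these lattices of type $A_2$ give prime factors.
\end{abstract}

\section{Introduction}\label{sec1}

This paper is about pairs of commuting von~Neumann subalgebras in
$\cl N=L^\infty(X)\rtimes\Gamma$, where $\Gamma$ is a lattice in a simple Lie
group $G$ and acts on a probability space $X$, preserving the measure. We ask
whether both members of such a pair can be nonamenable. Nothing is assumed about
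the action, or about the position of the subalgebras relative to $L^\infty(X)$
and $L(\Gamma)$, and the two subalgebras may generate a very small part of
$\cl N$. We determine the lattices for which such a pair can occur, and find
that the answer depends only on the restricted root system of $G$.

When $G$ has real rank one, the question was answered by Ozawa,
\cite{Oz1,Oz2}, who showed that every type ${\rm II}_1$ subalgebra of $\cl N$
has an amenable relative commutant. His proof rests on bi-exactness, which
already fails for $SL_3(\bb Z)$, \cite{Sa}. For higher rank, Boutonnet, Ioana
and Peterson, \cite{BIP}, showed that bi-exactness survives along a part of the
boundary of $\Gamma$. Zimmer, \cite{Zi}, and Drimbe and Houdayer, \cite{DH},
proved primeness and strong primeness for the orbit equivalence relations of
these actions, so their theorems concern decompositions which respect
$L^\infty(X)$. Primeness at the level of factors was obtained in \cite{DHI} for
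irreducible lattices in products of rank one groups, and the corresponding
problems for simple groups are discussed in \cite[Section 6]{Io}. The recent
preprint \cite{OA} describes the finite index correspondences of twisted group
factors of lattices with property (T). Our concern is with general actions and
with subalgebras of arbitrary index.

The simple Lie groups with trivial center and restricted root system $A_2$ are
$PSL_3(\bb R)$, $PSL_3(\bb C)$, $PSL_3(\bb H)$ and $E_{6(-26)}$. Our main result,
Theorem~\ref{thm6.2}, states that for every action of every discrete subgroup of
one of these groups, and every von~Neumann subalgebra $\cl P\subseteq\cl N$,
\begin{equation}\label{eq1.1}
\cl P\text{ has no amenable direct summand}\quad\Longrightarrow\quad
\cl P'\cap\cl N\text{ is amenable}.
\end{equation}
So, for example, no group measure space factor of $SL_3(\bb Z)$ contains
$L(\bb F_2\times\bb F_2)$ or $L(PSp_4(\bb Z))$. Ozawa's stronger conclusion is
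false here, since $L(\bb F_2)\ovt\cl R$ does embed for a suitable action, where
$\cl R$ is the hyperfinite type ${\rm II}_1$ factor. Such a tensor product can
never have finite index when $\Gamma$ is a lattice (Theorem~\ref{thm6.4}), and in
particular the factors $\cl N$ are prime. Finally, Theorem~\ref{thm7.2} shows
that (\ref{eq1.1}) holds for all actions of a lattice in a simple Lie group $G$
if and only if $G$ has real rank one or root system $A_2$.

The method is one of near containment. Popa, Sinclair and Smith, \cite{PSS},
building on Christensen's work, \cite{Ch}, compared subalgebras in the norm
\[
\|\phi\|_{\infty,2}=\sup\{\|\phi(x)\|_2\colon \|x\|\le1\}.
\]
They showed that a two sided estimate in this norm produces an exact spatial
isomorphism and controls normalizers, while a one sided estimate need not give
an embedding. The estimates that we meet are one sided, and the containing space
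is not an algebra. Let $W_R$ be the set of elements of $\Gamma$ whose Cartan
projection is within $R$ of a wall of the Weyl chamber, and let $1_{W_R}$ be the
projection of $L^2(\cl N)$ onto the Fourier series supported in $W_R$. We say
that a subalgebra $\cl Q$ \emph{lies along the walls} if
\begin{equation}\label{eq1.2}
\lim_{R\to\infty}\|(I-1_{W_R})\bb E_{\cl Q}\|_{\infty,2}=0.
\end{equation}
The relative commutant in (\ref{eq1.1}) has this property. That step is a
uniform version of the arguments in \cite{Oz2} and \cite[Sections 5, 6]{BIP}.
The new part of the paper is the proof that (\ref{eq1.2}) forces $\cl Q$ to be
amenable. In type $A_2$, inversion interchanges the two walls. If $h$ and $g$ lie
far out along the same wall and point in different directions, then $h^{-1}g$ is
far from both walls, and it determines $h$ and $g$ up to a bounded number of
choices. Since $\cl Q$ is a $*$-algebra, this gives orthogonality relations
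between the directions in which elements of $\cl Q$ go to infinity. These
relations produce a projection valued measure on the projective plane which
commutes with the right action of the normalizer of $\cl Q$.

The paper is arranged as follows. Section~\ref{sec2} fixes notation and states
the known results that we use. Section~\ref{sec3} contains three lemmas on the
geometry of $G$, and Section~\ref{sec4} proves (\ref{eq1.2}) for relative
commutants. The projection valued measure is constructed in Section~\ref{sec5}
and applied in Section~\ref{sec6}. The last section gives the examples which
show that the results cannot be improved. The essential points are
Lemma~\ref{lem3.3}, Proposition~\ref{pro5.3} and Theorem~\ref{thm6.1}, and the
reader may wish to begin with these.

Neither freeness nor ergodicity of the action is needed for (\ref{eq1.1}), and
$\Gamma$ need not be a lattice. We prove nothing about primeness outside type
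$A_2$.

\section{Preliminaries}\label{sec2}

Until Section~\ref{sec7}, $G$ is a connected simple Lie group with trivial
center and restricted root system $A_2$, $P_0$ is a minimal parabolic subgroup,
and $\Gamma$ is a discrete subgroup of $G$. We fix a measure preserving action
of $\Gamma$ on a standard probability space $X$, and put $\cl B=L^\infty(X)$ and
$\cl N=\cl B\rtimes\Gamma$, with canonical trace $\tau$ and unitaries $u_\gamma$.
The $*$-algebra of finite sums $\sum b_\gamma u_\gamma$, $b_\gamma\in\cl B$, is
denoted by $\cl N_0$. The notation $\cl Q\subseteq z\cl Nz$ means that $\cl Q$ is
a von~Neumann subalgebra whose identity is the projection $z$.

Let $H=L^2(\cl N,\tau)$, and write $\lambda(x)\xi=x\xi$ and $\rho(x)\xi=\xi x$.
Each $\xi\in H$ has a Fourier series $\sum\xi_\gamma u_\gamma$ with
$\xi_\gamma\in L^2(X)$, and $\ell^\infty(\Gamma)$ acts on $H$ by multiplying the
coefficients. The space $\wt H=H\otimes\ell^2(\Gamma)$ is an $\cl N$--bimodule
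under
\begin{equation}\label{eq2.1}
\wt\lambda(bu_s)=\lambda(bu_s)\otimes\lambda_s,\qquad
\wt\rho(x)=\rho(x)\otimes1,
\end{equation}
where $\lambda_s$ is left translation on $\ell^2(\Gamma)$.

The first lemma collects the results from the literature on which we depend. We
write $\overline{\cl N}$ for the complex conjugate algebra.

\begin{lem}\label{lem2.1}
\begin{itemize}
\item[\rm (i)] {\rm (\cite[Theorem 2.1, Corollary 2.3]{Po})} If
$\cl Q\subseteq z\cl Nz$ is of type ${\rm II}_1$, then there are unitaries
$a_n\in\cl Q$ such that $\|1_Fa_n\|_2\to0$ for every finite $F\subseteq\Gamma$.
\item[\rm (ii)] {\rm (\cite{Co}, \cite[Lemma 2.2]{Ha})} If a finite von~Neumann
algebra $\cl P$ is not amenable, then there are a nonzero central projection
$p\in\cl P$ and unitaries $w_1,\dots,w_r\in\cl Pp$ such that
$\|r^{-1}\sum w_i\otimes\overline{w_i}\|_{\min}<1$.
\item[\rm (iii)] {\rm (\cite[Lemma 4.3.8, Theorem 5.4.1]{BO})} The action of
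$\Gamma$ on $G/P_0$ is amenable. That is, for each finite $S\subseteq\Gamma$ and
$\delta>0$ there are a finite $S'\subseteq\Gamma$ and a continuous map
$\theta\colon G/P_0\to{\rm Prob}(S')$ with
$\|\theta(s\xi)-s\theta(\xi)\|_1\le\delta^2$ for $s\in S$ and $\xi\in G/P_0$.
\item[\rm (iv)] {\rm (\cite[Theorems 5.1.7, 10.2.9, Corollary 9.4.1]{BO})} The
norm closure $\cl A$ of $\cl N_0$ is an exact $C^*$-algebra, and so by
Kirchberg's theorem it is locally reflexive. That is, for each finite
dimensional operator system $E\subseteq\cl A^{**}$, the inclusion map is a point
ultraweak limit of completely positive contractions $E\to\cl A$.
\item[\rm (v)] {\rm (\cite{EL})} If $\cl M$ is a type {\rm I} von~Neumann algebra,
then the product map on $\cl M\otimes\cl M'$ is contractive for the minimal norm.
\end{itemize}
\end{lem}

The next lemma replaces the unitaries in (ii) by finite Fourier series. This use
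of local reflexivity is due to Ozawa, \cite{Oz1}.

\begin{lem}\label{lem2.2}
If $\cl P\subseteq z\cl Nz$ is not amenable, then it has a nonzero central
projection $p$ with the following property. For each $\vp>0$ there are unitaries
$w_1,\dots,w_r\in\cl Pp$ and contractions $x_1,\dots,x_r\in\cl N_0$ such that
$\|x_i-w_i\|_2<\vp$ and
\begin{equation}\label{eq2.2}
\Big\|\frac1r\sum_{i=1}^r\wt\lambda(x_i)\wt\rho(x_i^*)\Big\|<\vp,\qquad
\Big\|\frac1r\sum_{i=1}^r\wt\lambda(x_i)\wt\rho(w_i^*)\Big\|<\vp.
\end{equation}
\end{lem}

\begin{proof}
Take $p$ from Lemma~\ref{lem2.1} (ii). The powers of
$r^{-1}\sum w_i\otimes\overline{w_i}$ are averages of the same form, so we may
assume that this operator has norm less than $\vp$. Regard $\cl N$ as a direct
summand of $\cl A^{**}$, and apply Lemma~\ref{lem2.1} (iv) to the operator system
spanned by $1$, the $w_i$ and their adjoints. After taking convex combinations,
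we obtain a completely positive contraction $\phi$ into $\cl A$ with
$\|\phi(w_i)-w_i\|_2<\vp$ for each $i$. The contractions $x_i=\phi(w_i)$ satisfy
\begin{equation}\label{eq2.3}
\Big\|\frac1r\sum x_i\otimes\overline{x_i}\Big\|_{\min}<\vp,\qquad
\Big\|\frac1r\sum x_i\otimes\overline{w_i}\Big\|_{\min}<\vp,
\end{equation}
and a small norm perturbation places them in the unit ball of $\cl N_0$.

The unitary $\xi\otimes\delta_s\mapsto u_s^*\xi\otimes\delta_s$ on $\wt H$
commutes with $\wt\rho(\cl N)$. It conjugates $\wt\lambda(\cl N)$ into
$\lambda(\cl B)\ovt B(\ell^2(\Gamma))$, a type I algebra which also commutes with
$\wt\rho(\cl N)$. Since $\overline y\mapsto\wt\rho(y^*)$ is a representation of
$\overline{\cl N}$, (\ref{eq2.2}) follows from (\ref{eq2.3}) and
Lemma~\ref{lem2.1} (v).
\end{proof}

\section{Elements near the walls}\label{sec3}

We use the standard structure theory of $G$, for which \cite{Kn} is a reference.
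Fix a Cartan decomposition $G=K\exp(\mathfrak a^+)K$ compatible with $P_0$. Let
$\mu\colon G\to\mathfrak a^+$ be the Cartan projection onto the closed positive
chamber, and let $\alpha,\beta$ be the simple roots. We abbreviate
$\alpha(\mu(g))$ and $\beta(\mu(g))$ to $\alpha(g)$ and $\beta(g)$. The map $\mu$
is proper, and
\begin{equation}\label{eq3.1}
\|\mu(xgy)-\mu(g)\|\le\|\mu(x)\|+\|\mu(y)\|.
\end{equation}
Let $H_\alpha,H_\beta$ be the basis of $\mathfrak a$ dual to $\alpha,\beta$, and
put $A_t=\exp(tH_\alpha)$ and $B_t=\exp(tH_\beta)$. Let $P\supseteq P_0$ be the
parabolic subgroup whose Levi factor is the centralizer of $H_\alpha$, and let
$Y=G/P$. The elements $A_{-t}xA_t$ remain bounded when $t\ge0$ and $x$ ranges
over a compact subset of $P$. The same is true of $a^{-1}xa$ when
$a\in\exp(\mathfrak a^+)$ and $x$ ranges over a compact subset of $P_0$.

Let $w_0\in K$ represent the longest element of the Weyl group. The hypothesis on
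the root system gives
\begin{equation}\label{eq3.2}
A_{-t}w_0=w_0B_t,\qquad \alpha(g^{-1})=\beta(g),\qquad G=P\sqcup Pw_0P.
\end{equation}
For each $g\in G$ we fix a decomposition
\begin{equation}\label{eq3.3}
g=k_gA_{\alpha(g)}B_{\beta(g)}k_g',\qquad k_g,k_g'\in K,
\end{equation}
and define $y(g)=k_gP\in Y$. For $G=SL_3(\bb R)$, the numbers $\alpha(g)$ and
$\beta(g)$ are the logarithms of the ratios of consecutive singular values, $Y$
is the real projective plane, and $y(g)$ is the longest axis of the image of the
unit ball under $g$.

Let $\nu$ be the $K$--invariant probability measure on $G/P_0$, with image
$\overline\nu$ on $Y$. For $x$ in a compact subset of $G$, the measures $x\nu$
are dominated by a fixed multiple of $\nu$. The unipotent group $N^-$ opposite to
$P_0$ has an open conull orbit through the base point $o\in G/P_0$. Its roots are
$-\alpha$, $-\beta$ and $-\alpha-\beta$, so
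\begin{equation}\label{eq3.4}
A_tB_s\nu\to\delta_o\quad\text{as }s,t\to\infty.
\end{equation}
All limits of measures are weak$^*$ limits. In the same way, since the unipotent
radical opposite to $P$ has roots $-\alpha$ and $-\alpha-\beta$, the measures
$A_tB_s\overline\nu$ converge to the point mass at the base point of $Y$ as
$t\to\infty$, uniformly for $s\ge0$.

\begin{lem}\label{lem3.1}
For fixed $s,t\in G$, the distance between $y(sgt)$ and $sy(g)$ tends to $0$ as
$\alpha(g)\to\infty$.
\end{lem}

\begin{proof}
The measure $k_g't\overline\nu$ is dominated by a fixed multiple of
$\overline\nu$, so $gt\overline\nu-\delta_{y(g)}\to0$. By (\ref{eq3.1}),
$\alpha(sgt)\to\infty$, and so $sgt\overline\nu-\delta_{y(sgt)}\to0$. Translate
the first limit by $s$ and compare it with the second.
\end{proof}

The use of the measures $\gamma\nu$ in the next lemma follows \cite{BIP}. It is
important that the constants $c_R$ do not depend on $S$ or $\delta$.

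\begin{lem}\label{lem3.2}
There are constants $c_R>0$, $R>0$, with the following property. For each finite
$S\subseteq\Gamma$ and $\delta>0$, there are a finite $S'\subseteq\Gamma$ and
nonnegative unit vectors $\eta(\gamma),\eta_0(y)\in\ell^2(S')$, for
$\gamma\in\Gamma$ and $y\in Y$, such that $\eta_0$ is continuous and
\begin{itemize}
\item[\rm (i)] $\|\eta(s\gamma)-\lambda_s\eta(\gamma)\|\le\delta$ for all $s\in S$
and $\gamma\in\Gamma$;
\item[\rm (ii)] for each $t\in\Gamma$, $\|\eta(\gamma t)-\eta(\gamma)\|\to0$ as
$\min\{\alpha(\gamma),\beta(\gamma)\}\to\infty$;
\item[\rm (iii)] for each $R$, $\langle\eta(\gamma),\eta_0(y(\gamma))\rangle\ge
c_R$ for all but finitely many $\gamma$ with $\beta(\gamma)\le R$.
\end{itemize}
\end{lem}

\begin{proof}
For $n\in N^-$, the elements $A_tnA_{-t}$ converge to an element of $P$ as
$t\to\infty$. Thus $A_t\nu$ converges to a probability measure $\nu_0$ on the
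fiber $P/P_0$. The group $K\cap P$ commutes with $A_t$ and is transitive on this
fiber, so $\nu_0$ is its unique invariant probability measure. Consequently
$\nu_{kP}=k\nu_0$, for $k\in K$, defines a continuous family of measures indexed
by $Y$. Since $\nu_0$ has a smooth positive density and $P$ acts smoothly on the
fiber, there are constants $c_R>0$ with
\begin{equation}\label{eq3.5}
B_s\nu_0\ge4c_R^2\,\nu_0,\qquad 0\le s\le R.
\end{equation}
Take $\theta$ from Lemma~\ref{lem2.1} (iii), and define
\[
\eta(\gamma)=\Big(\int\theta\,d(\gamma\nu)\Big)^{1/2},\qquad
\eta_0(y)=\Big(\int\theta\,d\nu_y\Big)^{1/2}.
\]
The inequality $\|f^{1/2}-g^{1/2}\|_2^2\le\|f-g\|_1$ gives (i). By (\ref{eq3.4}),
both $\gamma\nu$ and $\gamma t\nu$ are asymptotic to $\delta_{k_\gamma o}$ when
$\alpha(\gamma)$ and $\beta(\gamma)$ tend to infinity, and this gives (ii).

If $\gamma\to\infty$ in $\Gamma$ with $\beta(\gamma)\le R$, then
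$\alpha(\gamma)\to\infty$ because $\Gamma$ is discrete. Hence $\gamma\nu$ is
asymptotic to $k_\gamma B_{\beta(\gamma)}\nu_0$, which dominates
$4c_R^2\,\nu_{y(\gamma)}$ by (\ref{eq3.5}). The lower limit of the inner product
in (iii) is therefore at least $2c_R$.
\end{proof}

We now come to the geometric fact which distinguishes $A_2$ from the other root
systems of rank two.

\begin{lem}\label{lem3.3}
Let $C$ and $D$ be disjoint compact subsets of $Y$, and let $R>0$. There are
constants $M$ and $T_0$ such that, on the set of pairs
$(h,g)\in\Gamma\times\Gamma$ satisfying
\begin{equation}\label{eq3.6}
\beta(h),\beta(g)\le R,\qquad\alpha(h),\alpha(g)\ge T_0,\qquad
y(h)\in C,\quad y(g)\in D,
\end{equation}
the following hold:
\begin{itemize}
\item[\rm (i)] $|\alpha(h^{-1}g)-\alpha(g)|<M$ and $|\beta(h^{-1}g)-\alpha(h)|<M$;
\item[\rm (ii)] the map $(h,g)\mapsto h^{-1}g$ is at most $M$--to--one.
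\end{itemize}
\end{lem}

\begin{proof}
In this proof, an element is called bounded if it lies in a compact set depending
only on $C$, $D$ and $R$. Put $s=\alpha(h)$ and $t=\alpha(g)$, so that
$h=k_hA_s\ell_h$ and $g=k_gA_t\ell_g$ with $\ell_h$ and $\ell_g$ bounded. The
element $k_h^{-1}k_g$ lies in a compact subset of $G\setminus P=Pw_0P$. The orbit
map $P\times P\to Pw_0P$ is open, so $k_h^{-1}k_g=xw_0x'$ with $x,x'\in P$
bounded. By (\ref{eq3.2}),
\begin{equation}\label{eq3.7}
h^{-1}g=c\,B_sA_t\,c',\qquad c=\ell_h^{-1}(A_{-s}xA_s)w_0,\quad
c'=(A_{-t}x'A_t)\ell_g.
\end{equation}
Both $c$ and $c'$ are bounded, so (i) follows from (\ref{eq3.1}). We also note
that
\begin{equation}\label{eq3.8}
hcB_s=k_hxw_0\quad\text{is bounded}.
\end{equation}

Suppose that $(h_1,g_1)$ is a second pair with $h_1^{-1}g_1=h^{-1}g$, and let
$s_1,t_1,c_1,c_1'$ be the corresponding quantities. By (i), $s-s_1$ and $t-t_1$
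are bounded. Put $a=B_sA_t$ and $d=c_1^{-1}c$. Then $d$ is bounded, and comparing
the two versions of (\ref{eq3.7}) shows that $d'=a^{-1}da$ is bounded. We claim
that $B_{-s}dB_s$ is bounded.

We have $d(a\nu)=a(d'\nu)$, and by (\ref{eq3.4}) both $a\nu$ and $ad'\nu$ are
uniformly close to $\delta_o$ when $T_0$ is large. Thus we can choose $T_0$ so
that $do$ lies in a fixed compact neighborhood of $o$ in $N^-o$. Then $d=nq$,
where $n\in N^-$ and $q\in P_0$ are bounded. Both $a^{-1}qa$ and $B_{-s}qB_s$ are
bounded. It follows that $a^{-1}na$ is bounded, and hence so is
${\rm Ad}(a^{-1})\log n$. Since ${\rm Ad}(A_t)$ is a contraction on the Lie
algebra of $N^-$, the vector
\[
{\rm Ad}(B_{-s})\log n={\rm Ad}(A_t){\rm Ad}(a^{-1})\log n
\]
is bounded, and this proves the claim.

By the claim and (\ref{eq3.8}), the element
\[
h_1h^{-1}=(h_1c_1B_{s_1})\,B_{s-s_1}\,(B_{-s}dB_s)\,(hcB_s)^{-1}
\]
is bounded, and so it lies in a fixed finite subset of $\Gamma$. Since $h_1$
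determines $g_1$, (ii) holds after increasing $M$.
\end{proof}

\section{Near containment of relative commutants}\label{sec4}

For $R>0$, define
\begin{equation}\label{eq4.1}
W_R=\{\gamma\in\Gamma\colon\min\{\alpha(\gamma),\beta(\gamma)\}\le R\}.
\end{equation}
A norm bounded set $\cl S\subseteq\cl N$ \emph{lies along the walls} if
\[
\lim_{R\to\infty}\ \sup_{x\in\cl S}\|x-1_{W_R}x\|_2=0.
\]
For the unit ball of a subalgebra this is (\ref{eq1.2}). The sets $W_R$ are
symmetric, and by (\ref{eq3.1}) each $sW_Rt$ is contained in some $W_{R'}$. Thus
if $\cl S$ lies along the walls, then so do $\cl S^*$, $x\cl S$ and $\cl Sx$ for
$x\in\cl N_0$. By approximation in the $\|\cdot\|_2$--norm, the same is true for
all $x\in\cl N$.

Given a family $\eta$ as in Lemma~\ref{lem3.2}, we define an isometry
$U\colon H\to\wt H$ by
\begin{equation}\label{eq4.2}
U(\xi u_\gamma)=\xi u_\gamma\otimes\eta(\gamma),\qquad\xi\in L^2(X).
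\end{equation}
Isometries of this kind were used for bi-exact groups in \cite{CS}. For
$b,b'\in\cl B$ and $s,t\in\Gamma$, the operator
\begin{equation}\label{eq4.3}
U\lambda(bu_s)\rho(b'u_t)-\wt\lambda(bu_s)\wt\rho(b'u_t)U
\end{equation}
sends $\xi u_\gamma$ to
$bu_s\xi u_\gamma b'u_t\otimes(\eta(s\gamma t)-\lambda_s\eta(\gamma))$. These
vectors are orthogonal for distinct $\gamma$. On the vectors supported in a set
$E\subseteq\Gamma$, the norm of (\ref{eq4.3}) is therefore at most
\begin{equation}\label{eq4.4}
\|b\|\,\|b'\|\sup_{\gamma\in E}\|\eta(s\gamma t)-\lambda_s\eta(\gamma)\|.
\end{equation}

\begin{pro}\label{pro4.1}
If $\cl P\subseteq z\cl Nz$ has no amenable direct summand, then
$\cl P'\cap z\cl Nz$ lies along the walls.
\end{pro}

\begin{proof}
Let $\cl S$ be the unit ball of $\cl P'\cap z\cl Nz$. We show first that $\cl Sp$
lies along the walls, where $p$ is the projection of Lemma~\ref{lem2.2}. Fix
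$\vp>0$, take $w_i$ and $x_i$ from that lemma, and put
\[
T=\frac1r\sum\lambda(x_i)\rho(x_i^*),\qquad
\wt T=\frac1r\sum\wt\lambda(x_i)\wt\rho(x_i^*).
\]
The operator $UT-\wt TU$ is a finite sum of operators of the form (\ref{eq4.3}).
By (\ref{eq4.4}) and Lemma~\ref{lem3.2} (i), (ii), we may choose first $\eta$ and
then $R$ so that $\|(UT-\wt TU)(I-1_{W_R})\|\le\vp$. Since $\|\wt T\|<\vp$,
\begin{equation}\label{eq4.5}
\|T(I-1_{W_R})\|\le2\vp.
\end{equation}
Choose $R'$ so that $(I-1_{W_{R'}})T1_{W_R}=0$. If $x\in\cl Sp$, then
$w_ixw_i^*=x$, and so $\|x-Tx\|_2\le2\vp$. Hence
\[
\|(I-1_{W_{R'}})x\|_2\le\|x-Tx\|_2+\|T(I-1_{W_R})x\|_2\le4\vp,
\]
as required.

This argument applies to every direct summand of $\cl P$. By maximality, $z$ is
the sum of orthogonal central projections $p_j\in\cl P$ for which $\cl Sp_j$ lies
along the walls. The partial sums of $\sum_jxp_j$ converge to $x$ in the
$\|\cdot\|_2$--norm, uniformly for $x\in\cl S$, and the result follows.
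\end{proof}

\section{Spectral measures on the projective plane}\label{sec5}

Let $\Gamma^+=\{\gamma\in\Gamma\colon\alpha(\gamma)>\beta(\gamma)\}$. For
$f\in C(Y)$ define $\wt f\in\ell^\infty(\Gamma)$ by
\begin{equation}\label{eq5.1}
\wt f(\gamma)=f(y(\gamma))\,1_{\Gamma^+}(\gamma).
\end{equation}
The map $f\mapsto\wt f$ is a $*$-homomorphism. We write $(sf)(y)=f(s^{-1}y)$. A
norm bounded sequence $(a_n)$ in $\cl N$ is called \emph{escaping} if it lies
along the walls and $\|1_Fa_n\|_2\to0$ for every finite $F\subseteq\Gamma$. In
this case $(a_n^*)$, $(xa_n)$ and $(a_nx)$ are also escaping, for each
$x\in\cl N$.

\begin{lem}\label{lem5.1}
Let $(a_n)$ be escaping and let $f\in C(Y)$. For $b\in\cl B$, $s\in\Gamma$ and
$x\in\cl N_0$,
\begin{equation}\label{eq5.2}
\|\wt{sf}(bu_sa_n)-bu_s\wt f(a_n)\|_2\to0,\qquad
\|\wt f(a_nx)-\wt f(a_n)x\|_2\to0.
\end{equation}
\end{lem}

\begin{proof}
It is enough to show that, for $s,t\in\Gamma$, the bounded function
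$\gamma\mapsto\wt{sf}(s\gamma t)-\wt f(\gamma)$ vanishes at infinity on each
$W_R$. When $\gamma\to\infty$ in $W_R$, we have
$|\alpha(\gamma)-\beta(\gamma)|\to\infty$. By (\ref{eq3.1}), the elements $\gamma$
and $s\gamma t$ are eventually either both outside $\Gamma^+$ or both inside it.
In the first case the function is zero. In the second $\alpha(\gamma)\to\infty$,
and Lemma~\ref{lem3.1} applies.
\end{proof}

For the rest of this section $\cl Q\subseteq z\cl Nz$ lies along the walls, and
$\cl E$ is the set of escaping sequences of contractions in $\cl Q$. Fix a free
ultrafilter $\omega$ on $\bb N$. For $a=(a_n)\in\cl E$, define a positive map
$\Phi_a\colon C(Y)\to B(H)$ by the weak operator limit
\begin{equation}\label{eq5.3}
\Phi_a(f)=\lim_{n\to\omega}\rho(a_n)^*\wt f\rho(a_n).
\end{equation}
Equivariant maps of this sort are analogous to the boundary realizations of free
group representations studied in \cite{KS}.

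\begin{lem}\label{lem5.2}
Let $a\in\cl E$ and $f\in C(Y)$. Then
\begin{itemize}
\item[\rm (i)] $\lambda(bu_s)\Phi_a(f)=\Phi_a(sf)\lambda(bu_s)$ for $b\in\cl B$ and
$s\in\Gamma$;
\item[\rm (ii)] if a unitary $v\in z\cl Nz$ normalizes $\cl Q$, then
$vav^*\in\cl E$ and $\Phi_{vav^*}(f)=\rho(v)^*\Phi_a(f)\rho(v)$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to test both identities on contractions $x,x'\in\cl N$, viewed as
vectors in $H$. Part (i) is the first limit in (\ref{eq5.2}), applied to the
escaping sequence $(xa_n)$.

For (ii), the second limit in (\ref{eq5.2}) gives
\[
\lim_{n\to\omega}\langle\wt f(xva_nx_0),x'va_nx_0\rangle
=\lim_{n\to\omega}\langle\wt f(xva_n),x'va_nx_0x_0^*\rangle
\]
for every contraction $x_0\in\cl N_0$. Both sides are continuous in $x_0$ for the
$\|\cdot\|_2$--norm on the unit ball, so by Kaplansky's theorem we may take
$x_0=v^*$. As $a_nv^*v=a_n$, the right side is then
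$\langle\Phi_a(f)xv,x'v\rangle$.
\end{proof}

\begin{pro}\label{pro5.3}
If $a,b\in\cl E$ and $f_1,f_2\in C(Y)$ have disjoint supports, then
\begin{equation}\label{eq5.4}
\Phi_b(f_1)\Phi_a(f_2)=0.
\end{equation}
\end{pro}

\begin{proof}
We may assume that $0\le f_1,f_2\le1$. Let $C$ and $D$ be their respective
supports. Fix contractions $x,x'\in\cl N$, and put
\[
\xi_n=\wt{f_2}(xa_n),\qquad\zeta_m=\wt{f_1}(x'b_m),\qquad c_{m,n}=b_m^*a_n.
\]
Then $c_{m,n}$ is a contraction in $\cl Q$, and
\begin{align}
\langle\Phi_a(f_2)x,\Phi_b(f_1)x'\rangle
&=\lim_{m\to\omega}\lim_{n\to\omega}\langle\xi_na_n^*,\zeta_mb_m^*\rangle\nonumber\\
\label{eq5.5}
&=\lim_{m\to\omega}\lim_{n\to\omega}\tau(\zeta_m^*\xi_nc_{m,n}^*),
\end{align}
where the product $\zeta_m^*\xi_n$ is taken in $L^1(\cl N,\tau)$.

Let $\vp>0$. Choose $R$ so that all $xa_n$ and $x'b_m$ are within $\vp$ of the
range of $1_{W_R}$. Let $M$ and $T_0$ be the constants of Lemma~\ref{lem3.3} for
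$C$, $D$ and $R$, and let $T\ge\max\{T_0,2M\}$. On $\Gamma^+\cap W_R$ we have
$\beta\le R$, and only finitely many elements of this set have $\alpha<T$. So,
for large $n$, the vector $\xi_n$ is within $2\vp$ of a finite partial sum
$\xi=\sum_g\xi_gu_g$ of its Fourier series, taken over elements with
$\beta(g)\le R$, $\alpha(g)\ge T$ and $y(g)\in D$. For large $m$ we approximate
$\zeta_m$ in the same way by $\zeta=\sum_h\zeta_hu_h$, where $y(h)\in C$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq5.6}
|\tau(\zeta_m^*\xi_nc_{m,n}^*)|\le4\vp+|\langle\zeta^*\xi,c_{m,n}\rangle|.
\end{equation}

The coefficients of $\xi$ satisfy
\[
\sum_g|\xi_g|^2\le\bb E_{\cl B}(xa_na_n^*x^*)\le1,
\]
and similarly $\sum_h|\zeta_h|^2\le1$. In the expansion
$\zeta^*\xi=\sum_{h,g}u_h^*\zeta_h^*\xi_gu_g$, the term indexed by $(h,g)$ belongs
to $\cl Bu_{h^{-1}g}$. Lemma~\ref{lem3.3} (ii) therefore gives
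\begin{equation}\label{eq5.7}
\|\zeta^*\xi\|_2^2\le M\sum_{h,g}\|\zeta_h^*\xi_g\|_2^2
=M\,\tau\Big(\sum_h|\zeta_h|^2\sum_g|\xi_g|^2\Big)\le M.
\end{equation}
By Lemma~\ref{lem3.3} (i), $\zeta^*\xi$ is supported outside $W_{T-M}$. Combining
(\ref{eq5.5})--(\ref{eq5.7}), we obtain
\[
|\langle\Phi_a(f_2)x,\Phi_b(f_1)x'\rangle|\le
4\vp+M^{1/2}\,\|(I-1_{W_{T-M}})\bb E_{\cl Q}\|_{\infty,2}.
\]
The constant $M$ is independent of $T$. Let $T\to\infty$, and then let $\vp\to0$.
\end{proof}

In the next theorem, a projection valued measure is not required to assign the
identity to the whole space.

\begin{thm}\label{thm5.4}
Let $\cl Q\subseteq z\cl Nz$ be a nonzero type ${\rm II}_1$ subalgebra which lies
along the walls. There is a projection valued Borel measure $e$ on $Y$, with
values in $B(H)$, such that
\begin{itemize}
\item[\rm (i)] $\lambda(u_s)e(E)\lambda(u_s)^*=e(sE)$ for $s\in\Gamma$;
\item[\rm (ii)] each $e(E)$ commutes with $\rho(v)$ for every unitary $v\in z\cl Nz$
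which normalizes $\cl Q$;
\item[\rm (iii)] the $*$-homomorphism $\pi(f)=\int f\,de$ satisfies
\[
\Phi_a(f)=\pi(f)\Phi_a(1)=\Phi_a(1)\pi(f),\qquad a\in\cl E,\quad f\in C(Y);
\]
\item[\rm (iv)] there is a sequence $a\in\cl E$ of unitaries of $\cl Q$ with
$\langle\Phi_a(1)1,1\rangle>0$, and in particular $e\ne0$.
\end{itemize}
\end{thm}

\begin{proof}
Each $\Phi_a$ is integration against a positive operator valued Borel measure,
which we also denote by $\Phi_a$. The indicator functions of two disjoint compact
sets are decreasing limits of continuous functions with disjoint supports. Thus
(\ref{eq5.4}) gives $\Phi_b(E)\Phi_a(F)=0$ for disjoint compact sets $E$ and $F$,
and inner regularity extends this to disjoint Borel sets.

Let $H_E$ be the closed span of the ranges of $\Phi_a(F)$, taken over all
$a\in\cl E$ and all Borel sets $F\subseteq E$, and let $e(E)$ be the projection
onto $H_E$. Disjoint sets give orthogonal subspaces. If $E$ is a countable
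disjoint union of sets $E_j$, then $\Phi_a(F)=\sum_j\Phi_a(F\cap E_j)$ strongly
for $F\subseteq E$, and so $H_E=\bigoplus_jH_{E_j}$. Hence $e$ is a projection
valued measure.

Part (i) follows from Lemma~\ref{lem5.2} (i). We have
$\Phi_a(F)\rho(z)=\Phi_a(F)$, so Lemma~\ref{lem5.2} (ii) gives
\[
\rho(v)^*\Phi_a(F)=\Phi_{vav^*}(F)\rho(v)^*.
\]
Thus $H_E$ is invariant under $\rho(v)^*$, and also under $\rho(v)$ since $v^*$
normalizes $\cl Q$. This proves (ii). From
$\Phi_a(Y)=\Phi_a(E)+\Phi_a(Y\setminus E)$ we get $e(E)\Phi_a(Y)=\Phi_a(E)$, and
(iii) follows by integrating and taking adjoints.

By Lemma~\ref{lem2.1} (i), $\cl E$ contains a sequence $(a_n)$ of unitaries of
$\cl Q$. By (\ref{eq3.2}), the sets $\Gamma^+$ and $(\Gamma^+)^{-1}$ are disjoint
and cover all but finitely many elements of each $W_R$. Therefore
\[
\|1_{\Gamma^+}a_n\|_2^2+\|1_{\Gamma^+}a_n^*\|_2^2\to\tau(z),
\]
and one of the sequences $(a_n)$, $(a_n^*)$ satisfies (iv).
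\end{proof}

\section{Commuting subalgebras}\label{sec6}

We now apply the spectral measure. The action of $\Gamma$ on $Y$ is not amenable
in general, so the existence of $e$ does not by itself imply that $\cl Q$ is
amenable. We use the near containment a second time, through Lemma~\ref{lem3.2}
(iii), to compare the almost equivariant isometry $U$ with an operator built from
$e$.

\begin{thm}\label{thm6.1}
Every subalgebra $\cl Q\subseteq z\cl Nz$ which lies along the walls is amenable.
\end{thm}

\begin{proof}
Suppose not. After cutting by a central projection, we may assume that $\cl Q$ is
nonzero and has no amenable direct summand, and so is of type ${\rm II}_1$. After
cutting again, we may assume that the conclusion of Lemma~\ref{lem2.2} holds for
$\cl Q$ with $p=z$. Take $\pi$ and the sequence $a$ from Theorem~\ref{thm5.4}, and
put
\[
J_n=1_{\Gamma^+}\rho(a_n),\qquad\sigma=\langle\Phi_a(1)1,1\rangle>0.
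\]
All limits in this proof are along $\omega$.

We record three properties of the contractions $J_n$. By Lemma~\ref{lem5.1},
$J_n\lambda(x)-\lambda(x)J_n\to0$ strongly for $x\in\cl N_0$, and consequently
\begin{equation}\label{eq6.1}
(J_n\otimes1)\wt\lambda(x)-\wt\lambda(x)(J_n\otimes1)\to0\quad\text{strongly}.
\end{equation}
By Lemma~\ref{lem5.2} (i), $\Phi_a(1)$ commutes with $\lambda(\cl N)$. Hence, for
each unitary $w\in\cl Q$,
\begin{equation}\label{eq6.2}
\lim\|J_nw\|_2^2=\langle\Phi_a(1)w^*w,1\rangle=\sigma.
\end{equation}
Finally, for real $f\in C(Y)$ and $\xi\in H$, the limit of
$\|\wt fJ_n\xi-J_n\pi(f)\xi\|_2^2$ is
\begin{equation}\label{eq6.3}
\big\langle\big(\Phi_a(f^2)-\pi(f)\Phi_a(f)-\Phi_a(f)\pi(f)
+\pi(f)\Phi_a(1)\pi(f)\big)\xi,\xi\big\rangle=0,
\end{equation}
by Theorem~\ref{thm5.4} (iii).

Fix $R$ so that $\|x-1_{W_R}x\|_2^2\le\sigma/2$ on the unit ball of $\cl Q$, and
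put $c=c_R\sigma/2$ and $\vp=c/4$. Take $w_i$ and $x_i$ from Lemma~\ref{lem2.2}
for this $\vp$. By (\ref{eq4.4}) and Lemma~\ref{lem3.2} (i), we may then choose
$\eta$ and $\eta_0$ so that the isometry (\ref{eq4.2}) satisfies
\begin{equation}\label{eq6.4}
\|U\lambda(x_i)-\wt\lambda(x_i)U\|\le\vp,\qquad1\le i\le r.
\end{equation}
Write $\eta_0(y)=\sum_{s\in S'}f_s(y)\delta_s$, where $f_s\in C(Y)$ and
$\sum f_s^2=1$. Define contractions $U_0,V\colon H\to\wt H$ by
\[
U_0\xi=\sum_{s\in S'}\wt{f_s}\xi\otimes\delta_s,\qquad
V\xi=\sum_{s\in S'}\pi(f_s)\xi\otimes\delta_s.
\]
Theorem~\ref{thm5.4} (ii) gives $Vw_i=\wt\rho(w_i)V1$, and so (\ref{eq6.3})
implies that
\begin{equation}\label{eq6.5}
\lim\|U_0J_nw_i-(J_n\otimes1)\wt\rho(w_i)V1\|=0.
\end{equation}

The sequence $(w_ia_n)_n$ is escaping and lies in the unit ball of $\cl Q$, and
\[
\langle UJ_nw_i,U_0J_nw_i\rangle=\sum_{\gamma\in\Gamma^+}
\|(w_ia_n)_\gamma\|_2^2\,\langle\eta(\gamma),\eta_0(y(\gamma))\rangle.
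\]
All terms in this sum are nonnegative. Keeping those with $\gamma\in W_R$, and
using (\ref{eq6.2}) and Lemma~\ref{lem3.2} (iii), we find that
\begin{equation}\label{eq6.6}
\lim\,\langle UJ_nw_i,U_0J_nw_i\rangle\ge c_R(\sigma-\sigma/2)=c.
\end{equation}
On the other hand, $\|w_i-x_i\|_2<\vp$ and
$\|J_nx_i-\lambda(x_i)J_n1\|_2\to0$, so (\ref{eq6.4}) gives
\begin{equation}\label{eq6.7}
\lim\|UJ_nw_i-\wt\lambda(x_i)UJ_n1\|\le2\vp.
\end{equation}
Substitute (\ref{eq6.5}) and (\ref{eq6.7}) into (\ref{eq6.6}), and apply
(\ref{eq6.1}) to $x_i^*$. The result is
\[
c-2\vp\le\lim\,{\rm Re}\,\big\langle UJ_n1,
(J_n\otimes1)\wt\lambda(x_i^*)\wt\rho(w_i)V1\big\rangle,\qquad1\le i\le r.
\]
Averaging over $i$ and using (\ref{eq2.2}), we reach
\[
2\vp=c-2\vp\le\Big\|\frac1r\sum\wt\lambda(x_i^*)\wt\rho(w_i)\Big\|<\vp,
\]
a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm6.2}
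Let $\Gamma$ be a discrete subgroup of a connected simple Lie group with trivial
center and restricted root system $A_2$. Let $\Gamma$ act on a standard
probability space $X$, preserving the measure, and let
$\cl N=L^\infty(X)\rtimes\Gamma$. If $z\in\cl N$ is a projection and
$\cl P\subseteq z\cl Nz$ has no amenable direct summand, then
$\cl P'\cap z\cl Nz$ is amenable.
\end{thm}

\begin{proof}
The relative commutant lies along the walls by Proposition~\ref{pro4.1}, and so
it is amenable by Theorem~\ref{thm6.1}.
\end{proof}

\begin{cor}\label{cor6.3}
If a tensor product $\cl P\ovt\cl Q$ of type ${\rm II}_1$ factors embeds in a
corner of $\cl N$, then $\cl P$ or $\cl Q$ is isomorphic to $\cl R$. When $\cl N$
is a factor, the same holds for embeddings in any amplification of $\cl N$.
\end{cor}

\begin{proof}
The first statement follows from Theorem~\ref{thm6.2} and the uniqueness of the
amenable type ${\rm II}_1$ factor, \cite{Co}. The second reduces to the first on
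cutting by a projection of sufficiently small trace in $\cl P$.
\end{proof}

The remaining tensor products are excluded in finite index by the invariance of
the spectral measure under the normalizer.

\begin{thm}\label{thm6.4}
Suppose that $\Gamma$ preserves no probability measure on $Y$, as is the case when
$\Gamma$ is a lattice. If $\cl N$ is a factor, then no subfactor of finite index
in $\cl N$ is a tensor product of two type ${\rm II}_1$ factors.
\end{thm}

\begin{proof}
A measure on $Y$ which is invariant under a lattice can be averaged over
$G/\Gamma$ to give a $G$--invariant measure. That measure would have to be
$\overline\nu$, which is not invariant under $A_t$. So lattices satisfy the
hypothesis.

Suppose that $\cl M=\cl P\ovt\cl Q$ has finite index in $\cl N$. The hypothesis
implies that $\Gamma$ is not amenable, and so neither $\cl N$ nor $\cl M$ is
amenable. We may thus assume that $\cl P$ is not amenable. By
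Proposition~\ref{pro4.1}, $\cl Q$ lies along the walls. Let $e$ be the measure of
Theorem~\ref{thm5.4}. The unitaries of $\cl P$ and of $\cl Q$ normalize $\cl Q$,
so $e$ takes its values in $\rho(\cl M)'$. This is the basic construction for
$\cl M\subseteq\cl N$, a finite factor containing $\lambda(\cl N)$. Composing its
trace with $e$ gives a nonzero finite measure on $Y$, which is
$\Gamma$--invariant by Theorem~\ref{thm5.4} (i). This contradicts the hypothesis.
\end{proof}

\section{Lattices in simple Lie groups}\label{sec7}

In this section $G$ is any connected noncompact simple Lie group with trivial
center. We show that the crossed products of a lattice contain those of all
discrete subgroups of infinite covolume. The construction combines the usual
coupling of two discrete subgroups of $G$, which Sako used in \cite{Sa} to show
that $SL_3(\bb Z)$ is not bi-exact, with a Poisson suspension.

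\begin{pro}\label{pro7.1}
Let $\Gamma$ be a lattice in $G$, and let $\Delta$ be a discrete subgroup which is
not a lattice. For each probability measure preserving action of $\Delta$ on a
standard space $X_0$, there is a free ergodic probability measure preserving
action of $\Gamma$ on a space $X$ such that $L^\infty(X_0)\rtimes\Delta$ embeds
unitally in $L^\infty(X)\rtimes\Gamma$.
\end{pro}

\begin{proof}
Normalize Haar measure so that $G/\Gamma$ has volume 1. Let $\Delta\times\Gamma$
act on $G\times X_0$ by $(d,\gamma)(g,x)=(dg\gamma^{-1},dx)$, and let
$Z=\Delta\backslash(G\times X_0)$, an infinite nonatomic measure space on which
$\Gamma$ acts. Both groups have measurable fundamental domains, so
$L^\infty(G\times X_0)\rtimes(\Delta\times\Gamma)$ is isomorphic, preserving
traces, to each of
\[
\big(L^\infty(G/\Gamma\times X_0)\rtimes\Delta\big)\ovt B(\ell^2(\Gamma)),\qquad
\big(L^\infty(Z)\rtimes\Gamma\big)\ovt B(\ell^2(\Delta)).
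\]
Thus $L^\infty(X_0)\rtimes\Delta$ embeds in a corner of trace 1 of the second
algebra.

Let $X$ be the product of the Poisson suspension of $Z$ with a Bernoulli shift of
$\Gamma$. The action on $X$ is free. An orthonormal basis $\{f_j\}$ of a nonzero
finite dimensional invariant subspace of $L^2(Z)$ would give a finite
$\Gamma$--invariant measure with density $\sum|f_j|^2$. Projecting it to
$\Delta\backslash G$ and averaging over $\Gamma\backslash G$ would show that
$\Delta$ is a lattice. So there is no such subspace. The Koopman representation
of the Poisson suspension is the symmetric Fock space of $L^2(Z)$, and it follows
that the suspension is weakly mixing. Hence the action on $X$ is ergodic.

Let $\wt Z$ be the set of pairs $(x,\zeta)$, where $x\in X$ and $\zeta$ is a point
of its Poisson configuration. Give $\wt Z$ the measure obtained by integrating
counting measure over $X$. The map $(x,\zeta)\mapsto\zeta$ is equivariant and
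measure preserving, so it gives a trace preserving embedding of
$L^\infty(Z)\rtimes\Gamma$ in $L^\infty(\wt Z)\rtimes\Gamma$. A measurable
enumeration of the configurations identifies $\wt Z$ with $X\times\bb N$, where
$\Gamma$ acts through a cocycle $c$ with values in the permutations of $\bb N$.
Sending $L^\infty(\wt Z)$ to the diagonal operators and $u_\gamma$ to
$(u_\gamma\otimes1)c(\gamma,\cdot)$ gives a trace preserving embedding
\[
L^\infty(\wt Z)\rtimes\Gamma\subseteq
\big(L^\infty(X)\rtimes\Gamma\big)\ovt B(\ell^2(\bb N)).
\]
Altogether, $L^\infty(X_0)\rtimes\Delta$ embeds in a corner of trace 1 of an
infinite amplification of the factor $L^\infty(X)\rtimes\Gamma$. This corner is
isomorphic to the factor itself.
\end{proof}

\begin{thm}\label{thm7.2}
Let $\Gamma$ be a lattice in a connected noncompact simple Lie group $G$ with
trivial center. The following are equivalent:
\begin{itemize}
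\item[\rm (i)] for every probability measure preserving action of $\Gamma$, each
subalgebra of $L^\infty(X)\rtimes\Gamma$ with no amenable direct summand has an
amenable relative commutant;
\item[\rm (ii)] there is no free ergodic probability measure preserving action of
$\Gamma$ whose factor contains $L(\bb F_2)\ovt L(\bb F_2)$;
\item[\rm (iii)] $G$ has real rank one, or its restricted root system is $A_2$.
\end{itemize}
If the root system is $A_2$, then $\Gamma$ has a free ergodic probability measure
preserving action whose factor contains $L(\bb F_2)\ovt\cl R$.
\end{thm}

\begin{proof}
It is clear that (i) implies (ii). That (iii) implies (i) is
Theorem~\ref{thm6.2} in type $A_2$, and is Ozawa's theorem, \cite{Oz2}, in rank
one. (In rank one the proof of Proposition~\ref{pro4.1} applies with finite sets
$W_R$, and Lemma~\ref{lem2.1} (i) shows that the relative commutant is of type I.)

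Suppose that (iii) fails. Then there are two orthogonal restricted roots whose
sum and difference are not roots. In rank at least three, take two simple roots
which are not adjacent. In types $B_2$ and $BC_2$, take two orthogonal roots of
greatest length, and in type $G_2$ take any two orthogonal roots. The associated
copies of $\mathfrak{sl}_2(\bb R)$ commute. Since $G$ is linear, they give a
homomorphism $SL_2(\bb R)\times SL_2(\bb R)\to G$ with finite kernel and closed
image, and so $G$ has a discrete subgroup $\Delta\cong\bb F_2\times\bb F_2$. It
normalizes a nonzero proper Lie subalgebra, so by the Borel density theorem it is
not a lattice. Proposition~\ref{pro7.1}, with $X_0$ a point, shows that (ii) fails.

In type $A_2$, the copy of $\mathfrak{sl}_2(\bb R)$ attached to $\beta$ commutes
with $H_\alpha$. In the same way we obtain a discrete subgroup
$\Delta\cong\bb F_2\times\bb Z$ which is not a lattice. Let $\bb F_2$ act trivially
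on the circle $X_0$, and let $\bb Z$ act by an irrational rotation. Then
$L^\infty(X_0)\rtimes\Delta\cong L(\bb F_2)\ovt\cl R$, and
Proposition~\ref{pro7.1} gives the last statement.
\end{proof}

\end{document}
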